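\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\title{Cutting and Sewing:\\ An Approximation Scheme for Minimum Weight Steiner Triangulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial time approximation scheme for triangulating the convex hull of a planar point set with minimum total edge length, when extra vertices may be placed anywhere in the hull. It applies in particular to convex polygons. When extra vertices may also lie outside the hull, the same algorithm has approximation ratio $3+\epsilon$. Only large constant ratios were previously known for these problems. We charge all scales of a quadtree to the optimum at once, so that a sparse sample of the scales costs almost nothing, and we use an entropy bound to rejoin the triangulation where it has been cut.
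\end{abstract}

\section{Introduction}

A \emph{Steiner triangulation} of a finite set of \emph{sites} in the plane is a subdivision of their convex hull into triangles that meet in whole edges or vertices, with every site as a vertex. Its other vertices are \emph{Steiner points}, and its \emph{weight} is the total length of its edges. Although Steiner points increase the number of edges, they can greatly reduce the weight. The \emph{minimum weight Steiner triangulation} problem asks for a Steiner triangulation that is as light as possible. In a variant, which we call the \emph{exterior} problem, Steiner points may lie anywhere, and one triangulates the convex hull of the enlarged point set.

Clarkson~\cite{Cla} gave a logarithmic approximation for minimum weight Steiner triangulation. Eppstein~\cite{Epp94} used quadtrees to obtain constant ratios for point sets and convex polygons; his ratio for the exterior problem is $316$. Constant ratios were later obtained for polygons with holes~\cite{CL} and in three dimensions~\cite{CD}. Whether there is an approximation scheme has remained open (see Arora's survey~\cite{AroS}), and we know of no earlier scheme even with quasi-polynomial running time. Eppstein and Hadizadeh~\cite{EH} recently showed that even convex polygons can require interior Steiner points, ruling out the natural exact dynamic program for that case. The problem without Steiner points has a separate literature, including an NP-hardness proof~\cite{MR}, a quasi-polynomial approximation scheme~\cite{RS}, and small constant ratios~\cite{RW,AMM}. Those results do not tell us how many Steiner points to use or where to put them.

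Our starting point is Eppstein's analysis of hierarchical clustering and pants decomposition~\cite{Epp09}. He bounds the perimeters of quadtree squares at \emph{all} scales together by a constant times the optimum, by summing geometric series against a local feature size. We use the triangles of a near-optimal solution as the local features, and draw a further conclusion: if all scales together cost $O(\OPT)$, then one scale in every $M$ costs $O(\OPT/M)$. At those scales we can afford to cut the solution apart. To sew it together we use a second idea from the same paper, the entropy bound for recursive splitting. The result is a hierarchical clustering of the triangles in which each cluster has few boundary edges.

A separate difficulty is that Steiner points cannot simply be rounded to a grid. An arbitrarily small motion can invert a flat triangle, and repairing it may require a long new edge. Instead we give up a small fraction of the orientation constraints, chosen so that the others can be solved exactly.

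\section{New Results}

We obtain the following for every fixed $\epsilon>0$, without any general position assumption.

\begin{itemize}
\item Every set of $n$ sites has a Steiner triangulation within a factor $1+\epsilon$ of optimal with $2^{O(1/\epsilon)}n^2$ vertices (Lemma~\ref{few}).
\item For sites with rational coordinates, we find a Steiner triangulation within a factor $1+\epsilon$ of optimal in time polynomial in the bit length of the input (Theorem~\ref{ptas}). Taking the sites to be the corners of a convex polygon gives an approximation scheme for convex polygons.
\item The same algorithm approximates the exterior problem within a factor $3+\epsilon$ (Theorem~\ref{ext}).
\end{itemize}

\section{Triangulations and Seams}

Let $D$ be the convex hull of the $n$ sites, which we assume are not all collinear. Translate and scale so that $D$ contains the origin and has diameter between $1/2$ and $1$. From now on \emph{triangulation} means Steiner triangulation of $D$. We write $w(T)$ for the weight of $T$, and $\OPT$ for the infimum of the weights, so $1\le\OPT\le 3n$. A segment in $D$ is \emph{inner} if it is not contained in $\partial D$. The \emph{reach} $L(v)$ of a vertex is the largest diameter of a triangle incident to it. The sum of all reaches and the sum of all triangle diameters are both $O(w(T))$. We often use the fact that a noncrossing straight-line graph can be completed to a triangulation without new vertices.

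Fix a large integer $M$ and put $\delta=2^{-M}/M$. We aim for the ratio $1+O(1/M)$. Constants in $O$-notation are absolute. A \emph{bounded} quantity is at most a function of $M$, and a \emph{polynomial} one is polynomial in the input length for fixed $M$. Logarithms are binary.

\begin{lemma}\label{cover}
Consider a finite multiset of nondegenerate counterclockwise triangles in $D$, in which each directed inner segment occurs as a side exactly as often as its reverse. Then all points of $D$ that lie on no side are covered equally often. If they are covered once, the triangles meet only in whole edges or vertices.
\end{lemma}

\begin{proof}
A generic path in $D$ enters as many triangles as it leaves whenever it crosses a side. Suppose the multiplicity is one. If a vertex of one triangle lay in the relative interior of a side $e$ of another, then the one or two triangles with side $e$ would cover a neighborhood of that vertex in $D$, and would overlap the first triangle.
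\end{proof}

Suppose that an inner edge $pq$ has been subdivided by new Steiner points that are used only by the triangles on its left. We \emph{bend} these points to the left, moving $(1-t)p+tq$ by $\lambda t(1-t)(q-p)^\perp$ for a small $\lambda>0$. This opens a thin strictly convex polygon with side $pq$. A triangulation of this polygon is a \emph{seam}, and inserting it \emph{sews} the edge. The \emph{cost} of a seam is the sum of its triangle diameters in the limit $\lambda\to0$. The next lemma applies the splitting argument of~\cite{Epp09} to a path; it is also a form of the classical bound for alphabetic codes~\cite{GM}.

\begin{lemma}\label{seam}
An edge of length $\ell$ divided into $m\ge2$ parts of lengths $\ell_i$ has a seam of cost $O(\sum_i\ell_i\log(2\ell/\ell_i))$. Any subset $I$ of the parts contributes $O(\ell+\sum_{i\in I}\ell_i\log m)$ to this bound. In particular the cost is $O(\ell\log m)$.
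\end{lemma}

\begin{proof}
Take a part containing the midpoint. Its ends and the ends of the edge span a triangle or quadrilateral, which we triangulate at cost $O(\ell)$. Recurse on the portions before and after this part, each of length at most $\ell/2$. Part $i$ belongs to at most $\log(2\ell/\ell_i)$ subproblems, proving the first claim. The second follows from $x\log(1/x)\le x\log m+1/m$.
\end{proof}

\section{Sparse Triangulations}

This section shows that some near-optimal triangulation has few vertices and is nowhere too dense. Here and in the next two sections, the modifications that we make are existence arguments. The algorithm does not have to perform them.

\subsection{Bounding the Number of Steiner Points}

\begin{lemma}\label{few}
Some triangulation has weight $(1+O(\delta))\OPT$ and at most $N_0=2^{O(1/\delta)}n^2$ vertices. This holds for any $0<\delta<1$.
\end{lemma}

\begin{proof}
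Let $w(T)\le(1+\delta)\OPT$, let $r_t$ be the diameter of triangle $t$, and put
$$a(s)=\sum_t\min(s,r_t^2/s).$$
As $s$ ranges over all powers of two, each triangle contributes two geometric series, so $\sum_s a(s)=O(\OPT)$. Thus one of the $\lceil1/\delta\rceil$ largest powers of two below $\delta/n$ has $a(s)=O(\delta\,\OPT)$. Put $B=n+a(s)/s$, so that $sB=O(\delta\,\OPT)$. Let $U$ be the union of the triangles of diameter at most $s$. Its area is at most $s^2B$, and there are at most $B$ other triangles. These are separated from $U$ by $O(B)$ \emph{border edges}, each of length at most $s$.

Place a diameter of $D$ on the $x$-axis. Take a grid of side $s$ whose vertical lines miss all vertices, with the $x$-axis running along the middle of a row. Call a column \emph{plain} if its intersection with $D$ is nonempty, lies in both $U$ and this middle row, and has no site within horizontal distance $s$.

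Only $O(B)$ squares outside the plain columns meet $U$. Indeed, $O(B)$ squares are within distance $s$ of a border edge. If $Q$ is any other square meeting $U$, all points of $D$ within distance $s$ of $Q$ belong to $U$. Suppose that $Q$ contains a point of $D$ with $|y|\ge s/2$. That point and the diameter span a triangle with angle at least $\pi/3$ at the point, so $U$ has area $\Omega(s^2)$ near $Q$. There are $O(B)$ such squares. Otherwise $Q$ is in the middle row and contains all of $D$ in its column. This column is plain unless it is one of $O(n)$ columns near a site.

Erase the edges and Steiner points inside $U$ and along its part of $\partial D$, keeping the border edges, the sites, and $\partial D$ itself. Draw the grid within $U$, triangulate the resulting faces, and sew the border edges. Outside the plain columns this uses $O(B)$ edges of length $O(s)$.

A plain column meets $D$ in a trapezoid, with vertical sides of lengths $f_1,f_2$, that contains a segment of the axis. Its diagonal has length at most $s+f_1+f_2$. The terms $f_1+f_2$ sum to at most $2\,\mathrm{area}(U)/s=O(sB)$. The term $s$ is paid for by erased edges, because every generic vertical line through the column crossed an inner edge of $T$. If it did not, one triangle of diameter at most $s$ would have sides on both the upper and lower hulls, and their common endpoint would be a nearby site. So the weight grows by $O(sB)$, and the number of vertices is $O(B+1/s)$.
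\end{proof}

Fix a power of two $\sigma\le\delta/N_0$, sufficiently small in terms of $M$, with $1/\sigma$ polynomial. Until the construction of Section~\ref{cut}, all our triangulations will have $N$ vertices, where
\begin{equation}\label{size}
N\sigma=O(\delta\,\OPT),\qquad\text{and hence}\qquad N\le\sigma^{-2}.
\end{equation}

\subsection{Thinning Bundles of Edges}

A triangulation is \emph{$\sigma$-sparse} if, for each $\ell\ge\sigma$, each disk of radius $\ell$ meets $O(1)$ edges with lengths in $[\ell,2\ell]$. The same bound then holds for triangles with diameter in this range, and for vertices with reach in this range. The flips in the following proof are related to the diamond property of Das and Joseph~\cite{DJ}.

\begin{lemma}\label{thin}
There are absolute constants $c,c'>0$ with the following property. If a disk of radius $\ell$ meets more than $c$ edges with lengths in $[\ell,2\ell]$, then we can reduce the weight by $c'\ell$, keeping all vertices and adding at most $c$ Steiner points. Each new point can be placed anywhere on a specified segment of length $c'\ell$.
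\end{lemma}

\begin{proof}
Choose a large constant $k$, then a sufficiently small $\beta$, then a sufficiently small $\gamma$. For large $c$, the pigeonhole principle and a similarity transformation give $4k+3$ \emph{bundle edges} whose ends are within $\gamma$ of $(-1,0)$ and $(1,0)$. We may assume that no vertex is on the $y$-axis. List in order all edges that cross this axis, from the lowest bundle edge to the highest. They pass within $\gamma$ of the origin, and since they cross no bundle edge, their ends satisfy $|y|=O(\gamma(1+|x|))$. An edge $ab$ of the list has length $|a|+|b|-O(\gamma)$.

Consecutive edges are sides of one triangle, so a \emph{step} along the list, in either direction, replaces one end. The \emph{size} of the step is the absolute change in the distance of this end from the origin. The step is \emph{outward} if this distance increases and \emph{inward} otherwise. It is \emph{large} if its size exceeds $\beta$. An edge $ab$ is \emph{wide} if $|a|,|b|\ge1/2$. We can improve the triangulation in two situations.

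(A) \emph{A wide edge is followed by $k$ steps, none of them large.} Call these edges $g_0,\dots,g_k$, and change coordinates so that $g_0$ runs from $(0,0)$ to $(1,0)$. All their ends are then within $1/k$ of these two points. On each of $g_1,\dots,g_{k-1}$ add a point with $x\in[2/k,3/k]$, and join these points in order by a path. On $g_1$ and $g_{k-1}$ add another point with $x\in[4/k,5/k]$, and join these two. Do the same symmetrically at the right end. Erase the portions of $g_2,\dots,g_{k-2}$ between the two paths, saving $k-O(1)$. Three faces are long: a central quadrilateral and the two outermost triangles, which now have seven vertices each. The other affected faces have diameter $O(1/k)$ and total complexity $O(k)$. So all new edges, including those needed to triangulate, have total length $O(1)$.

(B) \emph{A large outward step arrives at a wide edge, and one of the next $k$ steps is inward.} Let $ab$ be the edge just before the first such inward step. It is wide. Each neighboring edge in the list is obtained by replacing an end, say $a$, with a point $p$ such that $|p|\le|a|$. The ray $ap$ makes an acute angle with the ray from $a$ to the origin. Triangle $abp$ therefore has angle at most $\pi/2+O(\gamma)$ at $a$, and it has angle $O(\gamma)$ at $b$. Whether the two neighbors replace the same end or different ends, it follows that the two triangles on $ab$ form a strictly convex quadrilateral. Flip its diagonal.

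If both neighbors replace $a$, the new diagonal has length at most $|a|+O(\gamma)$, since its ends lie within $O(\gamma)$ of a narrow cone at the origin. We save $1/2-O(\gamma)$ and stop. Otherwise the flip exchanges the order of the two steps, and saves the sum of their sizes, less $O(\gamma)$. The inward step has moved one place earlier, and we repeat. Within $k$ flips we either stop or exchange it with the large step. The net saving is at least $\beta-O(k\gamma)$.

Suppose neither situation occurs in either direction. Then once a large outward step arrives at a wide edge, induction shows that all later steps are outward, and that any $k$ consecutive later steps include a large one. Now walk upward from the middle bundle edge. The first large step occurs within $k$ steps and leaves a wide edge. Either it or its reverse is a large outward step arriving at a wide edge, with at least $k+1$ bundle edges still ahead. Among those edges $|a|+|b|$ must increase by more than $\beta$. But $|a|+|b|$ is within $2\gamma$ of $2$ for every bundle edge, a contradiction.
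\end{proof}

\subsection{Separating the Steiner Points}

\begin{lemma}\label{prep}
There is a $\sigma$-sparse triangulation of weight $(1+O(\delta))\OPT$, satisfying~\eqref{size}, that has minimum weight for its vertex set, and in which every set of Steiner points of diameter at most $\sigma^{10}$ has bounded size.
\end{lemma}

\begin{proof}
To \emph{clean} a triangulation, alternately replace it by a lightest one on the same vertices and apply Lemma~\ref{thin} with some $\ell\ge\sigma$, until that lemma no longer applies. Starting from weight $(1+O(\delta))\OPT$, this takes $O(\delta\,\OPT/\sigma)$ rounds and so preserves~\eqref{size}. There is room to place each new point more than $\sigma^{10}$ from all other vertices, and we do so.

Clean the triangulation of Lemma~\ref{few}, and order its Steiner points by decreasing reach. Call one \emph{crowded} if at least $K$ earlier ones lie within distance $\sigma^{10}$. If $v$ is crowded and $L(v)\ge\sigma$, sparsity gives a vertex $u$ within that distance with $L(u)\ge2^{\Omega(K)}L(v)$. Charge $L(v)$ to $u$. By sparsity again, the charges to $u$ form a geometric series of sum $2^{-\Omega(K)}L(u)$. The edges at $v$ of length at least $\sigma$ have total length $O(L(v))$, and all edges shorter than $\sigma$ have total length $O(N\sigma)$. So for a suitable $K=O(\log(1/\delta))$, the edges at crowded vertices have total length $O(\delta\,\OPT)$. The same bound holds for the diameters of the triangles at these vertices.

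On each edge of length at least $3\sigma^6$ at a crowded vertex $v$, add a point within $\sigma^6$ of $v$ and more than $\sigma^{10}$ from all other vertices. Each affected triangle becomes a convex polygon with at most nine vertices. Cut off its crowded corners as ears, one at a time, stopping early if an ear is the whole remaining polygon. Triangulate what is left. This costs $O(\delta\,\OPT)$ in all, and now every triangle at a crowded vertex has diameter $O(\sigma^6)$.

Delete the crowded vertices and complete the remaining graph to a triangulation. Each new edge lies in a connected union of these small triangles, so the new edges have total length $O(N^2\sigma^6)=O(\delta)$. Any set of Steiner points of diameter at most $\sigma^{10}$ now has at most $K$ members. A second cleaning preserves this property and restores the others.
\end{proof}

\section{Candidate Steiner Points}

We next move the Steiner points into a set of polynomial size that can be computed from the sites alone.

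\subsection{Shallow Systems of Inequalities}

A graph has \emph{treedepth} at most $d$ if its nodes can be arranged in a rooted forest with at most $d$ levels, so that every edge joins a node to one of its ancestors. Dvo\v{r}\'ak and Sereni~\cite{DS} proved that every graph of treewidth at most $t$ has, for each positive integer $a$, a random node set containing each node with probability at most $1/a$, whose removal leaves treedepth at most a function of $t$ and $a$. We need a version in which only some nodes may be removed.

\begin{lemma}\label{depth}
Let $G$ be a planar bipartite graph with sides $S$ and $\Gamma$. There is a random set $X\subseteq S$, containing each node with probability at most $2/M$, such that $G-X$ has bounded treedepth.
\end{lemma}

\begin{proof}
Following Baker~\cite{Bak}, perform a breadth first search from a node of $S$ in each nontrivial component, and put into $X$ the layers in a random even residue class modulo $2M$. What remains has treewidth $t=O(M)$. Extend it to a chordal graph $G'$ of the same treewidth, ordered so that the later neighbors of each node form a clique of size at most $t$. Apply the cited theorem to $G'$ with $a=M(t+1)$, obtaining a set $Y$. Add to $X$ each node of $S$ that belongs to $Y$ or has a later neighbor in $Y$.

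Take a forest of bounded height for $G'-Y$. We must restore the nodes of $\Gamma\cap Y$, which are pairwise nonadjacent in $G$. The neighbors in $G-X$ of such a node are all later than it and outside $Y$. They form a clique in $G'-Y$, so they lie on one path from a root. Attach the node as a leaf below the deepest of them, or make it a root if there are none.
\end{proof}

\begin{lemma}\label{cad}
Fix $d$, and let $F$ be a family of rational polynomials of degree at most two in $z_1,\dots,z_d$. In polynomial time we can find a set $R$ of rationals with the following property. Suppose that real variables form the nodes of a rooted forest with at most $d$ levels. Impose finitely many constraints $f>0$ or $f<0$, where each $f\in F$ depends only on some prefix $z_1,\dots,z_i$ and is evaluated on the variables along a path of $i$ nodes from a root. If the constraints have a solution, they have one with all values in $R$.
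\end{lemma}

\begin{proof}
We use cylindrical algebraic decomposition~\cite{Col}, which takes polynomial time in fixed dimension. It partitions each $\mathbb R^i$, $i\le d$, into cells, so that each cell projects onto a cell of $\mathbb R^{i-1}$ and the members of $F$ in the first $i$ variables have constant sign on each cell. It also provides sample points, each extending the sample point of the projected cell. For open cells these can be taken rational. Let $R$ consist of their coordinates.

Perturb a solution so that every path from a root gives a point in an open cell. Replace each variable by the last coordinate of the sample point for the path ending at it. By induction, each path now gives the sample point of its original cell, so all signs are preserved.
\end{proof}

\subsection{Stacks of Thin Triangles}

A \emph{frame} is a rotation of the axes through an angle $2\arctan(i\sigma^{10})$, for an integer $0\le i<\sigma^{-10}$. These rotations are rational. In a random frame, the vertical direction lies in a given angular interval of length $\phi$ with probability $O(\phi+\sigma^{10})$.

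Let $T$ be given by Lemma~\ref{prep}. By~\eqref{size}, in some frame all lines through two vertices have slope at most $\sigma^{-5}$ in absolute value. Use this frame. The \emph{base} of a triangle joins its leftmost and rightmost vertices. The triangle is \emph{thin} if its third vertex is within vertical distance $\sigma^{10}$ of the base, and \emph{thick} otherwise. A thick triangle has horizontal extent at least $\sigma^{15}/2$. Its area, side lengths, and angles are therefore at least $\sigma^{26}$, and each of its sides has horizontal extent at least $\sigma^{32}$.

\begin{lemma}\label{flip}
We can flip edges of $T$ so that no two thin triangles have the same base, moving the ends of each edge by $O(\sigma^6)$ in total.
\end{lemma}

\begin{proof}
Two thin triangles with the same base form a strictly convex quadrilateral. Flipping the base reduces the number of vertices in its horizontal range, so at most $3N^2$ such flips are possible. We may view a flip as trimming the edge at both ends and then moving each end vertically by at most $\sigma^{10}$. All vertical motions total $O(N^2\sigma^{10})=O(\sigma^6)$. Since $T$ had minimum weight for its vertices, the total length trimmed is no larger.
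\end{proof}

Perform these flips. If the triangle across the base of a thin triangle is also thin, call it the \emph{parent}. Parents have greater horizontal extent, so the thin triangles form a binary forest. A thin triangle and its descendants form a \emph{stack}. By induction, a stack is a simple polygon bounded by the base of its first triangle and an $x$-monotone \emph{chain} through all its vertices. Apart from its ends, the chain is strictly on one side of the base, within vertical distance $O(N\sigma^{10})=O(\sigma^8)$. Its length exceeds that of the base by at most $2\sigma^{10}$ per triangle.

The base of a maximal stack either lies on $\partial D$ or is a side of a thick triangle, its \emph{roof}. The \emph{price} of the stack is the length of its base in the first case, and the diameter of its roof in the second. The prices total $O(\OPT)$.

Give the roots of the forest depth zero, and choose $j\in\{1,\dots,M\}$ so that the bases at depth $j$ have total length $O(\OPT/M)$. The \emph{top} of a maximal stack consists of its triangles of depth less than $j$. It has at most $2^M+1$ vertices.

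Partition all vertices into \emph{groups}, the components of the graph of chain edges of length at most $\sigma^{12}$. Each group has diameter at most $\sigma^{10}$, so it contains a bounded number of Steiner points. The incidence graph $G$ between maximal stacks and groups is planar: draw a star inside each stack and contract the groups. By Lemma~\ref{depth}, we can choose a set $X$ of maximal stacks, of total price $O(\OPT/M)$, such that $G-X$ has bounded treedepth. We call these stacks \emph{released}.

\begin{lemma}\label{move}
There is a set of rational points, computable from the sites in polynomial time, into which the Steiner points can be moved so that:
\begin{enumerate}
\item[(a)] Each coordinate changes by less than $\sigma^{200}$. Interior points of $D$ remain interior, and points within a side of $D$ remain within that side.
\item[(b)] Two vertices of one group keep their left-to-right order, and the slope between them changes by less than $\sigma^{100}$.
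\item[(c)] In an unreleased maximal stack, every noncollinear triple of vertices with at least two members in the top keeps its orientation.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each interior Steiner point two variables, and each boundary Steiner point one variable for its position along its side. Trap coordinates strictly between nearby multiples of $\sigma^{200}/2$, and slopes strictly between nearby multiples of $\sigma^{100}/2$. Then all three conditions follow from strict inequalities of degree at most two that hold at the original positions.

Say that a group \emph{carries} the variables of its vertices, and that an unreleased stack carries those of its top. Each node of $G-X$ carries a bounded number of variables. Each inequality uses variables carried by one node or by two adjacent nodes. The carriers of a variable form a star, so in a treedepth forest for $G-X$ one carrier is an ancestor of all the others. Assign the variable to this carrier, and replace each node by a path of its assigned variables. We obtain a forest with a bounded number $d$ of levels, in which the variables of each inequality lie on a path from a root.

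After naming each variable by its level, an inequality is specified by the frame, $O(1)$ sites or sides of $D$, $O(1)$ indices at most $d$, and at most one of the multiples above. Apply Lemma~\ref{cad} to the family of all polynomials that can be specified in this way. This family has polynomial size and does not depend on $T$. Output all points described by values in $R$, in all frames.
\end{proof}

\subsection{Rebuilding the Stacks}

The motion in Lemma~\ref{move} preserves the orientations of thick triangles and of the tops of unreleased stacks. Other thin triangles may be inverted, and we now replace them.

\begin{theorem}\label{cand}
In polynomial time we can find a set $C$ of rational points that contains the vertices of a $4\sigma$-sparse triangulation of weight $(1+O(1/M))\OPT$ satisfying~\eqref{size}.
\end{theorem}

\begin{proof}
Move the vertices as in Lemma~\ref{move}. Two vertices of a chain either belong to one group or were at least $\sigma^{18}$ apart horizontally. In both cases their order is preserved and their slope changes by less than $\sigma^{100}$. Thus chains remain monotone, and remain within vertical distance $O(\sigma^8)$ of their bases.

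We rebuild each released stack, and each stack that begins at depth $j$ in an unreleased one. Let its chain be $u=p_0,p_1,\dots,p_m=v$ from left to right, and assume by symmetry that it was below its base. We first find a \emph{lid}, a concave path $uu'v'v$ that is strictly above the chain except at its ends.

In an unreleased stack, the base is a lid by~(c). If the base is on $\partial D$, it is a lid by~(a). In these cases put $u'=u$ and $v'=v$. Otherwise the stack is released and has a roof. Let the lid have height
$$\sigma^{40}\min(x-x_u,\ x_v-x,\ \sigma^{40})$$
above the base, with corners $u'$ and $v'$. By the slope bound, the chain has height at most $2\sigma^{100}\min(x-x_u,x_v-x)$, so it is below the lid. The lid makes angles at most $\sigma^{40}$ with the base, so it lies in the triangle spanned by the base and the incenter of the roof. In particular, lids on different sides of a roof do not interfere. Remove from each roof the parts under its lids, and triangulate the remaining polygon, which has at most nine vertices.

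Next we copy the stack just below its lid. If $p_i$ is horizontally strictly between $u'$ and $v'$, take the point $(1-t)u'+tv'$ above it and lower this point by $\lambda t(1-t)$ to obtain $q_i$. For small $\lambda$, the point $q_i$ is still above $p_i$. For the remaining vertices on the left put $q_i=u'$, and for those on the right put $q_i=v'$. Each $q_i$ is within $O(\sigma^8)$ of $p_i$. The distinct $q_i$ form a strictly convex polygon. Triangulate it by replacing each $p_i$ by $q_i$ in the triangles of the stack, dropping triangles that collapse.

Between this polygon and the chain there remains a monotone polygon. Cut it by the segments $p_iq_i$, from the last $i$ with $q_i=u'$ through the first $i$ with $q_i=v'$. This leaves one triangle or quadrilateral for each chain edge in that range, and at most two end pockets of diameter $O(\sigma^8)$. Triangulate all of these.

All triangles are now positively oriented and lie in $D$. Their inner sides cancel, and their other sides add up to $\partial D$, so their total area is that of $D$. By Lemma~\ref{cover} they form a triangulation. It has $O(N)$ vertices.

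Each edge either has length $O(\sigma^6)$ or is a copy of an edge of $T$ with its ends moved by $O(\sigma^6)$, and each edge has $O(1)$ copies. This proves sparsity. An edge has more than one copy only if it lies on the boundary of a rebuilt stack or is a side of the roof of a released stack. By our choices of $j$ and $X$, such edges have total length $O(\OPT/M)$. The motions and short edges add only $O(N\sigma^6)$.

Given the frame, the side of the base, and $\lambda$, each new vertex is determined by at most three points from Lemma~\ref{move} or sites. The gaps between chain vertices and lids are positive rationals of polynomial bit length, so one value of $\lambda$ of polynomial bit length works in all cases. Let $C$ contain the sites and all points of $D$ that can arise in these ways.
\end{proof}

\section{Clustering the Triangles}

A \emph{hierarchical clustering} of a triangulation is a binary tree with the triangles as its leaves; the triangles below a node form a cluster. The triangulation has \emph{width} at most $W$ if, in some such tree, every cluster shares at most $W$ edges with the triangles outside it. We now make the width bounded, using randomly shifted grids as in Arora's approximation schemes~\cite{Aro}.

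\subsection{Walls at Widely Spaced Scales}

Let $T$ be the triangulation of Theorem~\ref{cand}. Choose $a\in\{0,\dots,M-1\}$ at random, put $s_j=2^{a-jM}$, and let $J$ be the last index with $s_J\ge4\sigma$. By~\eqref{size} and the definition of $\delta$,
$$Ns_J=O(\OPT/M).$$
The \emph{level} of a triangle is the largest $j\le J$ for which its diameter is at most $s_j$. Let $U_j$ be the union of the triangles of level at least $j$, so that $U_0=D$.

Choose a random frame, and nested grids of sides $s_1,\dots,s_J$ with a common shift whose coordinates are random multiples of $\sigma^{10}$ in $[0,s_1)$. Condition on having no two vertices on a vertical line and no vertex on a grid line. For each $a$ this event has probability at least $1/2$.

For $1\le j\le J$ there are two kinds of \emph{walls} of level $j$. The first are the lines of the grid of side $s_j$, to which we assign reach $s_j$. The second are \emph{posts}. Each vertex $v$ with $s_j<L(v)\le s_{j-1}$ has a post, of reach $L(v)$: the vertical segment through $v$ that spans its square in this grid. The walls of levels up to $j$ divide the plane into rectangles.

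Sparsity tells us nothing about the triangles of level $J$, so we cover them by larger sets. Take a maximal $s_J$-separated set of their vertices, and call the disks of radius $2s_J$ around these points \emph{blobs}. There are at most $N$ blobs, and each triangle of level $J$ lies in one. An \emph{object} is either a triangle of level less than $J$, whose \emph{size} is its diameter, or a blob, which has size $s_J$ and level $J$. For $\rho\ge r$, a disk of radius $\rho$ meets $O((\rho/r)^2)$ objects with sizes in $[r,2r]$.

A wall \emph{touches} an object if they intersect and the level of the wall is at most that of the object. In that case the reach $L$ of the wall is at least the size $r$ of the object. Define
$$\Phi=\sum_{\text{touching pairs}} r\,(L/r)^{1/8}.$$

\begin{lemma}\label{charge}
The expected value of $\Phi$ is $O(\OPT/M)$.
\end{lemma}

\begin{proof}
First fix $a$, and consider an object of size $r$ and level $j$. It meets $O(r/s_i)$ grid lines of level $i\le j$ in expectation. Their contributions form a geometric series of sum $O(r(r/s_j)^{7/8})$.

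Call a vertex of reach $L$ \emph{far} from the object if their distance exceeds $r(L/r)^{1/4}$. The post of a far vertex meets the object with probability $O((r/L)^{1/4})$, because its direction is random. It can do so only if the vertex is within distance $L$, and there are $O(1)$ such vertices for each dyadic range of $L$. Since touching requires $L>s_j$, far vertices contribute $O(r(r/s_j)^{1/8})$ in expectation.

Charge the remaining pairs to their vertices. A vertex of reach $L$, with a post of level $i$, is charged for $O((L/r)^{1/2})$ objects in each dyadic range of sizes $r\le s_i$. These contribute $O(L(r/L)^{3/8})$, and all ranges together contribute $O(L(s_i/L)^{3/8})$.

Now average over $a$. For any fixed length, the binary logarithm of its ratio to the next scale above it is, after rounding, uniform over $M$ consecutive integers. The same is true of the next scale below it. The contribution of each triangle therefore averages to $O(r/M)$, and that of each vertex to $O(L/M)$. The blobs contribute $O(Ns_J)$.
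\end{proof}

Fix choices for which $\Phi=O(\OPT/M)$.

\subsection{Cutting and Sewing}\label{cut}

Remove the walls of levels up to $j$ from the interior of $U_j$. The closures of the components are the \emph{cells} of level $j$. The only cell of level zero is $D$.

Every cell is convex. Indeed, a reflex angle of $U_j$ can occur only at a vertex of reach greater than $s_j$, and a post passes through that vertex. Moreover, a cell has at most eight inner sides. Each lies on a wall or on an edge of a triangle of smaller level, so both of its ends lie on walls. They are therefore on the boundary of the rectangle containing the cell, and a convex polygon has at most two corners on each side of that rectangle.

We build a new triangulation recursively. Each region in the recursion has a list of boundary vertices, some of which may have angle $\pi$; its \emph{edges} join consecutive vertices. We begin with $D$ and the sites on its boundary. A \emph{step} draws segments through the interior of a region, creating vertices at their ends and crossings. Each resulting subregion lists all vertices of this subdivision that lie on its boundary. Whenever an inner edge of the region is subdivided, we sew it on the side of that region, using Lemma~\ref{seam}. Thus no step changes the edges of a region as seen from outside. The steps are as follows.

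\begin{enumerate}
\item In a cell of level $j<J$, draw the edges of the triangles of level $j$. This produces convex \emph{pieces} of these triangles, and a possibly disconnected \emph{remainder} contained in $U_{j+1}$. Triangulate each piece using its listed vertices.
\item In the remainder, draw the walls of level $j+1$. Recurse on the resulting cells.
\item In a cell of level $J$, if some site in the cell is strictly inside its horizontal range, draw the vertical chord through that site, make the site a vertex, and repeat in both halves. When there is no such site, triangulate using the listed vertices.
\end{enumerate}

A site used in step~3 has no post and lies in only one cell, so it is used once. Any chain of nested steps therefore has length at most $H=2J+n$. No site lies in the relative interior of an inner edge of a region: the only wall or chord through a site is its own, and the site is a vertex when that segment is drawn. Hence sites are never bent, and they all become vertices.

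\begin{lemma}\label{width}
The construction gives a triangulation of width $2^{O(M)}$. Its vertices can be taken from a set $C'$ computable in polynomial time, with bending changing the weight by at most $1/M$.
\end{lemma}

\begin{proof}
By sparsity, a cell of level $j<J$ meets $2^{O(M)}$ triangles of level $j$ and $2^{O(M)}$ walls of level $j+1$. So steps~1 and~2 each create $2^{O(M)}$ vertices and faces. A vertex added to an existing edge is the end of a segment entering the region, and is thus a true corner of every later cell that lists it. Consequently, all vertices in the relative interior of an inner side of a cell were present when that side was first drawn. There are $2^{O(M)}$ of them. It follows that every cell and every remainder has $2^{O(M)}$ inner edges.

Regions in step~3 are intersections of a cell with a vertical slab, and have at most four more inner edges than the cell. The final ones contain at most two sites, so they have $2^{O(M)}$ vertices. Thus each region consists of $2^{O(M)}$ subregions and individual triangles, each with $2^{O(M)}$ inner edges. Merging these in any order gives width $2^{O(M)}$.

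To realize all seams at once, use the bending parameter $\lambda^{H+1-h}$ in a step at recursion depth $h\ge1$, computing displacements from the unbent positions. Triangles outside seams have positive area at $\lambda=0$. A seam triangle at depth $h$ has signed area $A\lambda^{H+1-h}$ plus terms of higher order, with $A>0$, because the ends of the sewn edge move by a higher power of $\lambda$ or not at all. For small $\lambda$, all triangles are therefore positively oriented and lie in $D$. Inner sides cancel and the total area is that of $D$, so Lemma~\ref{cover} applies.

Each unbent vertex is the intersection of two lines, each of which is a grid line, a vertical line through a point of $C$, or a line through two points of $C$. There are polynomially many such points over all frames and shifts. The areas above are polynomials in $\lambda$ whose coefficients have polynomial bit length, so a single $\lambda$ of polynomial bit length is small enough for all possibilities. A bent vertex is determined by three unbent points and a depth. We list all these points to form $C'$.
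\end{proof}

\subsection{The Cost of the Seams}

\begin{lemma}\label{cost}
Before bending, the construction has weight at most $w(T)+O(\Phi+Ns_J)$.
\end{lemma}

\begin{proof}
Twice the weight of a triangulation is the sum of its triangle perimeters plus the perimeter of $D$. An untouched triangle of level less than $J$ survives intact. It therefore suffices to bound the total diameter of the other new triangles. We may charge $O(r\log^2(4L/r))$ to each touching pair, since this is $O(r(L/r)^{1/8})$.

\emph{Pieces.} Suppose that a triangle of size $r$ and level $j<J$ is touched by $m\ge1$ walls. Only $O(1)$ distinct horizontal lines are among them, so its pieces have $O(m)$ edges in all. Triangulating them costs $O(r)$ per touching wall.

\emph{Seams along walls.} Consider an edge of a cell of level $j<J$ that lies on a wall of level $i\le j$. It has length at most $s_j$. Step~1 divides it into $2^{O(M)}$ parts, each either in $U_{j+1}$ or on the boundary of a piece. A part of length $x$ on a piece of a triangle of size $r$ contributes
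$$O(x\log(4s_j/x))=O(r\log(4s_j/r))$$
in Lemma~\ref{seam}. That triangle has $O(1)$ such parts per touching wall, and each such wall has reach at least $s_j$, so we can charge this amount.

By the second claim of Lemma~\ref{seam}, the rest of the cost of steps~1 and~2 is $O(M)$ per unit length on the parts in $U_{j+1}$, and $O(1)$ per unit length on the parts just considered. The latter is absorbed by the same charge. A portion of the wall inside a triangle of level $j'$ pays the former only at levels $i,\dots,j'-1$. In total it pays $O(M(j'-i))=O(\log(s_i/s_{j'}))$ per unit length on each side. The wall has length $O(r)$ inside an object of size $r$, so this is $O(r\log(4L/r))$ per touching pair. Portions in $U_J$ are charged to blobs that cover them.

\emph{Seams along edges of $T$.} Before step~3, such an edge of a region is subdivided only where a wall crosses it. Each crossing adds one seam triangle, whose diameter is at most that of the triangle of $T$ on the region's side of the edge. If the latter has level less than $J$, it is touched by the wall and we charge this pair. Otherwise the crossing is a vertex of a cell of level $J$, and costs $O(s_J)$.

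\emph{The last level.} Let $V$ be the number of points, other than sites, that are vertices of cells of level $J$. By planarity these cells have $O(n+V)$ edges in all. Step~3 makes at most $n$ cuts, so it and the crossings just deferred cost $O((n+V)s_J)$.

Each point counted by $V$ is where a wall meets a perpendicular wall, or $\partial D$, or an edge between a triangle of level $J$ and one of smaller level. Each edge of the last kind lies in a blob, and has posts at both ends. Consider a blob, and let $L$ be the largest reach of a wall meeting it; some grid line of level $J$ does meet it. By sparsity, $O(1)$ posts meet it for each dyadic range of reaches. So it meets $Y=O(\log(4L/s_J))$ distinct walls and, by planarity, contains $O(Y)$ edges of the last kind. It accounts for $O(Y^2)$ points of $V$. Charge their cost $O(s_JY^2)$ to the pair formed by this blob and its wall of reach $L$.
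\end{proof}

Theorem~\ref{cand} and Lemmas~\ref{charge}--\ref{cost} give our structure theorem.

\begin{theorem}\label{structure}
In polynomial time we can find a set $C'$ of rational points that contains the vertices of a triangulation of weight $(1+O(1/M))\OPT$ and width $W=2^{O(M)}$.
\end{theorem}

\section{The Approximation Scheme}

It remains to search over clusters with few boundary edges. Dynamic programs over regions of bounded complexity are familiar from other geometric problems~\cite{AW}. Lemma~\ref{cover} lets us avoid testing whether the regions overlap.

\begin{theorem}\label{ptas}
For every fixed $\epsilon>0$, given sites with rational coordinates, we can find in deterministic polynomial time a Steiner triangulation of their convex hull with weight at most $(1+\epsilon)\OPT$.
\end{theorem}

\begin{proof}
Compute $C'$, and a point $z\in D$ on no line through two points of $C'$. Allow every nondegenerate counterclockwise triangle in $D$ that has its vertices in $C'$ and contains no site except at its vertices. Its cost is its perimeter, approximated by a rational to within $1/(M|C'|)$.

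A \emph{state} is a pair $(B,b)$, where $B$ is a set of at most $W$ directed inner segments with ends in $C'$, and $b\in\{0,1\}$. A multiset of triangles has this state if its inner sides reduce to $B$ when opposite pairs are cancelled, and exactly $b$ of its triangles contain $z$. There are $|C'|^{O(W)}$ states. The states of two multisets determine whether their union has a state, and if so which one.

For each state and each $m=1,\dots,2|C'|$, we store at most one multiset of $m$ triangles. For $m=1$ it is the cheapest allowed triangle with that state. For larger $m$ it is the cheapest union of two stored multisets with the right total size and state. Output the cheapest stored multiset with state $(\emptyset,1)$.

By Lemma~\ref{cover} the output triangulates $D$. Every site lies in one of its triangles and so is a vertex. By induction, for each cluster of the triangulation in Theorem~\ref{structure}, the table has an entry of the same size and state and no greater cost. The output therefore has weight $(1+O(1/M))\OPT$. Take $M$ to be a sufficiently large multiple of $\lceil1/\epsilon\rceil$.
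\end{proof}

\begin{theorem}\label{ext}
For every fixed $\epsilon>0$, the exterior problem can be approximated within a factor $3+\epsilon$ in deterministic polynomial time.
\end{theorem}

\begin{proof}
Let $T$ be any solution of the exterior problem. Let $I$ be the length of its edges within the interior of $D$, and let $p$ be the perimeter of $D$. The outer boundary of $T$ encloses $D$, so $w(T)\ge I+p$.

Intersect the triangles of $T$ with $D$. The corners of $D$ are vertices of $T$, so all corners of each resulting convex face lie on the boundary of its triangle. There are thus at most six. A convex polygon with at most six corners can be triangulated by cutting off ears that share no polygon sides, and the diagonals then have total length at most its perimeter. The face perimeters sum to $2I+p$. We obtain a triangulation of $D$ of weight at most $3I+2p\le3w(T)$. Now apply Theorem~\ref{ptas} with $\epsilon/3$.
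\end{proof}

\section{Conclusion}

We have shown that minimum weight Steiner triangulation of a convex hull, and in particular of a convex polygon, has a polynomial time approximation scheme. The exponent of the running time grows very rapidly with $1/\epsilon$, mainly through Lemma~\ref{cad}. It would be interesting to make the exponent independent of $\epsilon$. We also leave open the complexity of the exact problem, and whether the infimum $\OPT$ is always attained.

For the exterior problem we obtain only the ratio $3+\epsilon$. When the boundary is not known in advance, its convexity imposes a long cycle of constraints on the Steiner points, and we do not know how to release a small fraction of these cheaply. Nonconvex domains raise a different difficulty, as their boundaries may contain bundles of edges that cannot be thinned.

\end{document}
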